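\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}

\title[Actions on rational homology spheres and products of spheres]
{Finite group actions on rational homology spheres and products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

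\begin{abstract}
We prove that rational homology spheres have Jordan homeomorphism group.
Now let $X$ be a connected smooth manifold with finitely generated homology.
We prove that $\Diff(X)$ is Jordan if the rational Betti numbers of $X$ add up
to at most $3$, and this bound is optimal. With no condition on the Betti
numbers, every finite subgroup of $\Diff(X)$ has a nilpotent subgroup whose index
and nilpotency class are bounded in terms of $X$. We show that no bound on the
class works for all manifolds, not even for simply connected products of spheres.
This answers in the negative a question of Csik\'os, Pyber and Szab\'o, and
characterizes the families of finite groups which are quotients of finite groups
acting effectively and smoothly on one closed connected manifold.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result and context}
A group is called \emph{Jordan} if there is a constant $C$ such that each of its
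finite subgroups contains an abelian subgroup of index at most $C$. Jordan's
classical theorem says that $\GL(d,\RR)$ has this property, and Ghys asked whether
diffeomorphism groups of compact manifolds have it too. Mundet i Riera
\cite[Theorem 1.2]{M19} proved that $\Diff(X)$ is Jordan when $X$ is acyclic, or
compact and connected with $\chi(X)\neq0$, or an integral homology sphere. He later
extended this to $\Homeo(X)$, and to all connected manifolds with finitely generated
homology and $\chi(X)\neq 0$ \cite{M24}. On the other hand, Csik\'os, Pyber and
Szab\'o showed that $\Diff(T^2\times S^2)$ is not Jordan \cite{CPS}. See
\cite{Msurvey} for a survey.

The problem of extending these results to rational homology spheres was raised in
\cite[\S1.3]{M19}. Our first theorem solves it. By a rational homology sphere we mean
a closed topological $d$-manifold, $d\geq1$, with the rational homology of $S^d$.
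We write $b(X)=\sum_j\dim H_j(X;\QQ)$.

\begin{theorem}\label{thm:main}
Let $X$ be a connected manifold with finitely generated $H_*(X;\ZZ)$. There are
constants $C,r$, depending only on $\dim X$ and $H_*(X;\ZZ)$, with the following
property. Let a finite group $G$ act effectively on $X$, and assume that either
\begin{enumerate}
\item $X$ is a rational homology sphere and the action is continuous, or
\item $X$ is smooth, $b(X)\leq3$, and the action is smooth.
\end{enumerate}
Then $G$ has an abelian subgroup of index at most $C$ which is generated by $r$ elements.
\end{theorem}

The number $3$ is optimal, since $\Diff(T^2\times D^3)$ is not Jordan \cite{M17}.
The constant $C$ has to depend on the torsion in $H_*(X;\ZZ)$, since every finite
group acts freely on some rational homology $3$-sphere \cite{CL}. The new case of
(2) is that of $b(X)=2$ and $\chi(X)=0$.

\subsection{Arbitrary manifolds}
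What is left of Jordan's theorem if nothing is assumed on the Betti numbers?
The main theorem of \cite{CPS} provides a nilpotent subgroup of bounded index,
with no control on its nilpotency class. For smooth actions we bound the class as well.

\begin{theorem}\label{thm:class}
Let $X$ be a connected smooth manifold with finitely generated $H_*(X;\ZZ)$. There are
constants $C,c$ such that every finite subgroup of $\Diff(X)$ has a nilpotent subgroup
of class at most $c$ and index at most $C$.
\end{theorem}

Csik\'os, Pyber and Szab\'o asked whether one can take $c=2$ for every compact smooth
manifold \cite[Question 1.5]{CPS}. This is true for closed $4$-manifolds \cite{MS},
and so is its analogue for birational automorphism groups in characteristic zero
\cite{Guld}. D.R. Szab\'o \cite{Sz} proved that all finite nilpotent groups of class $2$
and given rank act effectively on one compact manifold, and conjectured this to be sharp.
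The next theorem implies that the answer is negative.

\begin{theorem}\label{thm:products}
Let $\Gamma$ be a finitely generated torsion free nilpotent group of Hirsch length
$h\geq1$. Let $d_1,\dots,d_{h+1}$ be integers such that $d_1,\dots,d_h$ are odd and
$d_i\geq\max\{3,d_1+\dots+d_{i-1}\}$ for all $i$. Then every finite index subgroup of
$\Gamma$ contains a finite index normal subgroup $K$ of $\Gamma$ such that $\Gamma/K$ acts
freely and smoothly on $S^{d_1}\times\dots\times S^{d_{h+1}}$.
\end{theorem}

\begin{corollary}\label{cor:examples}
For every $c\geq 2$ there is a simply connected product $X_c$ of $c+2$ spheres with this
property: for every $C$, some finite group acting freely and smoothly on $X_c$ has no
nilpotent subgroup of class less than $c$ and index at most $C$. One can take
$$X_2=S^3\times S^3\times S^7\times S^{13},\qquad
X_3=S^3\times S^3\times S^7\times S^{13}\times S^{26}.$$
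\end{corollary}

\begin{proof}
Let $\Gamma=\ZZ^c\rtimes\ZZ$, where $\ZZ$ acts through a unipotent Jordan block. For each
prime $p\geq c$ it surjects onto $Q=(\ZZ/p)^c\rtimes\ZZ/p$, which has class $c$. By Theorem
\ref{thm:products}, some finite group $G$ surjecting onto $Q$ acts freely on $X_c$.
Any subgroup of $G$ of index less than $p$ still surjects onto $Q$.
\end{proof}

In particular $\Diff(X_2)$ is not Jordan. To our knowledge this is the first closed
simply connected example: the closed examples in \cite{CPS,M17,Sz} all fiber over tori.

Theorems \ref{thm:class} and \ref{thm:products} are converse to each other in the
following sense.

\begin{theorem}\label{thm:char}
For a family $\mathcal G$ of finite groups the following are equivalent.
\begin{enumerate}
\item There is a connected smooth manifold $X$ with finitely generated $H_*(X;\ZZ)$ such
that each $G\in\mathcal G$ is a quotient of a finite subgroup of $\Diff(X)$.
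\item The same holds with $X$ a simply connected product of spheres.
\item There are $C,c,r$ such that each $G\in\mathcal G$ has a nilpotent subgroup of index
at most $C$ and class at most $c$ which is generated by $r$ elements.
\end{enumerate}
\end{theorem}

We do not determine which families occur as subgroups of $\Diff(X)$, as opposed to quotients of
subgroups. Neither do we know whether Theorems \ref{thm:main}(2) and \ref{thm:class} hold
for continuous actions.

\subsection{Relation to earlier methods}
As in \cite{M24}, we use the results of \cite{CPS,CMPS} to reduce to $p$-groups. Hence all
the theorems above except Theorem \ref{thm:products} depend on the classification of finite
simple groups. The difficulty in Theorem \ref{thm:main} comes from the primes dividing the
torsion of $H_*(X;\ZZ)$, for which fixed point sets need not be homology spheres. We handle
them with a version of Smith theory for the growth rate of cohomology with $\ZZ/p^l$
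coefficients. The resulting constant is not effective. The proof of Theorem \ref{thm:class}
is a $p$-adic variant of the comparison of characters in a spectral sequence which
\cite{CPS} uses for automorphisms of order prime to $p$.

Building free actions one sphere at a time is a well known strategy, see Adem--Smith
\cite{AS}. So is the use of a regular neighborhood to make the action smooth, see Davis
\cite{Da}. In those works the dimensions of the spheres depend on the group. We keep them
fixed by exploiting the freedom to shrink $K$.

\subsection{Contents and notation}
Section \ref{s:prelim} collects the results that we quote. Sections \ref{s:pairs} and
\ref{s:small} contain the algebraic and the cohomological parts of the proof of Theorem
\ref{thm:main}, which is completed in Section \ref{s:main}. Theorem \ref{thm:class} is proved
in Section \ref{s:class}, and Theorems \ref{thm:products} and \ref{thm:char} in Section
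\ref{s:products}.

Manifolds are second countable, and may be noncompact or have boundary. A finite group has
rank at most $r$ if all its subgroups can be generated by $r$ elements. The center of $H$ is
$Z(H)$, and $\gamma_i(H)$ is the $i$-th term of its lower central series. For an abelian
group $A$ we denote by $A[m]$ its $m$-torsion, and we write $\len A=l$ if $|A|=p^l$.
The number of stabilizers of an action of $G$ on $Y$ is the number of distinct subgroups
$G_y$, $y\in Y$.

\section{Preliminaries}\label{s:prelim}

\subsection{Large finite groups acting on manifolds}
The following combines \cite[Theorem 1.4]{CPS} and \cite[Theorems 1.3 and 1.8]{CMPS}.

\begin{theorem}\label{thm:quoted}
Let $X$ be a manifold without boundary with finitely generated $H_*(X;\ZZ)$. There are
$C_0$ and $r$, depending only on $\dim X$ and $H_*(X;\ZZ)$, such that every finite group $G$
acting continuously and effectively on $X$ has rank at most $r$ and has a nilpotent subgroup
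of index at most $C_0$. If $G$ is a $p$-group, then it has a subgroup of index at most $C_0$
which acts on $X$ with at most $C_0$ stabilizers.
\end{theorem}

Let $X$ be a connected smooth manifold, and let $X'$ be the total space of the line bundle
$\Lambda^{\dim X}TX$ over the interior of $X$. Then $X'$ is canonically oriented, has no
boundary, and is homotopy equivalent to $X$. An effective smooth action on $X$ induces an
effective and orientation preserving smooth action on $X'$. Recall also that if a finite group
acts smoothly and effectively on a connected manifold, then the stabilizer of any point acts
faithfully on the tangent space at that point \cite[Lemma 2.1]{M19}.

\subsection{Equivariant cohomology}
By a \emph{$d$-space} we mean a locally closed subset of a $d$-manifold without boundary.
We denote by $H_c^*$ sheaf cohomology with compact supports. For a $d$-space it vanishes above
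degree $d$. Let a finite $p$-group $G$ act on a $d$-space $Y$. Smith's inequality
(\cite[Theorem II.19.7]{Br} and induction on $|G|$) reads
\begin{equation}\label{eq:smith}
\dim H_c^*(Y^G;\FF_p)\leq\dim H_c^*(Y;\FF_p).
\end{equation}

Let $R=\ZZ/p^l$. We use the equivariant cohomology with compact supports $H^*_{G,c}(Y;R)$,
see \cite[\S2.3]{CMPS}. It has a long exact sequence for each closed invariant subset, and
there is a spectral sequence
\begin{equation}\label{eq:ss}
E_2^{i,j}=H^i(G;H^j_c(Y;R))\Longrightarrow H^{i+j}_{G,c}(Y;R).
\end{equation}
A second spectral sequence with the same limit starts with $H_c^i(Y/G;\mathcal H^j)$, where the
stalks of $\mathcal H^j$ are the groups $H^j(G_y;R)$. Since $Y/G$ has dimension at most $d$,
it follows that
\begin{equation}\label{eq:kill}
m^{d+1}H^i_{G,c}(Y;R)=0\quad\text{for $i>d$, if $|G_y|$ divides $m$ for all $y\in Y$.}
\end{equation}

The periodic resolution of $\ZZ/p^l$ gives three more facts. If $G$ is cyclic, then $H^i(G;M)$ is
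a subquotient of $M$. If $G\simeq\ZZ/p^l$ acts trivially on $Y$, then
$H^i_{G,c}(Y;R)\simeq H_c^*(Y;R)$ for $i\geq d$. If $G\simeq(\ZZ/p^l)^2$ acts trivially on an
$R$-module $M$, then $H^i(G;M)\simeq M^{i+1}$. The last two hold because the differentials of
the resolution act as zero.

\section{Testing Jordan's property on groups of class two}\label{s:pairs}

We call two elements $x,y$ of a finite group a \emph{Heisenberg pair} if $z=[x,y]$ commutes
with $x$ and $y$. In that case $H=\la x,y\ra$ satisfies $[H,H]=\la z\ra\leq Z(H)$. If $z$ has
order $q$, then $H/Z(H)\simeq(\ZZ/q)^2$, with basis the images of $x$ and $y$.

\begin{lemma}\label{lem:pairs}
Let $G$ be a finite $p$-group of rank at most $r$ in which the commutator of every Heisenberg
pair has order at most $p^e$. Then $G$ has an abelian subgroup of index at most
$p^{(2e+3)r^2}$. If $e=0$ then $G$ is abelian.
\end{lemma}

\begin{proof}
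If $G$ is not abelian, take a noncentral $x$ in its second center and some $y$ not commuting with
$x$. This is a Heisenberg pair with nontrivial commutator, which proves the last statement.

Let $A$ be a maximal abelian normal subgroup of $G$. It is its own centralizer, so $G/A$ embeds
in the units of $\End(A)$. The additive group $\End(A)$ is generated by $r^2$ elements. Hence
$G_1=\{g\in G\mid g-1\in p^2\End(A)\}$ is a subgroup of index at most $p^{2r^2}$.

Let $g\in G_1$, and let $p^k$ be the additive order of $\phi=g-1=p^2\psi$. By the binomial
formula, $g^p-1\in p\phi\,(1+p\ZZ[\psi])$. By induction, $g^{p^j}-1=p^j\phi u$ for a unit $u$
commuting with $\phi$. Take $j=\lceil k/2\rceil$. Then $\theta=g^{p^j}-1$ satisfies $\theta^2=0$
and has additive order $p^{k-j}$. For every $a\in A$, the elements $g^{p^j}$ and $a$ form a
Heisenberg pair with commutator $\theta(a)^{\pm1}$. Therefore $k-j\leq e$, that is,
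$k\leq 2e+1$. So $g\mapsto g-1$ embeds $G_1/A$ in $\End(A)[p^{2e+1}]$, which has at most
$p^{(2e+1)r^2}$ elements.
\end{proof}

\section{Actions of $p$-groups on spaces with small cohomology}\label{s:small}

\subsection{Coefficients in $\FF_p$}
We start with a form of the classical counting argument which forbids free actions of
$(\ZZ/p)^2$ on spheres, cf. \cite{He}.

\begin{lemma}\label{lem:count}
Let $R=\ZZ/p^l$. Suppose that $E\simeq(\ZZ/p^l)^2$ acts on a $d$-space $Y$, and that the groups
$H_c^j(Y;R)$ are trivial $E$-modules of finite length $h^j$. Then for $0\leq a\leq d$,
$$(d+3)h^a\leq\len H^{d+2+a}_{E,c}(Y;R)+(2d+4)\sum_{j<a}h^j+(d+1)\sum_{j>a}h^j.$$
\end{lemma}

\begin{proof}
In \eqref{eq:ss} we have $\len E_2^{i,j}=(i+1)h^j$. Consider the position $(d+2,a)$. The
differentials leaving it end at the positions $(d+3+a-j,j)$ with $0\leq j<a$. Those reaching it
start at the positions $(d+1+a-j,j)$ with $j>a$. What survives is a subquotient of
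$H^{d+2+a}_{E,c}(Y;R)$.
\end{proof}

\begin{lemma}\label{lem:good}
Let $p$ be odd, and let a finite $p$-group $H$ act on a $d$-space $Y$ satisfying
$\dim H_c^*(Y;\FF_p)\in\{1,2\}$. If all stabilizers are normal in $H$, then $H/H_y$ is cyclic
for some $y\in Y$.
\end{lemma}

\begin{proof}
We use induction on the number of stabilizers. If there are at least two, let $S$ be a maximal
one. Then $Y^S$ and $Y\setminus Y^S$ are invariant and have fewer stabilizers than $Y$.
By \eqref{eq:smith} and the long exact sequence, one of them satisfies the hypothesis.

Suppose that $S$ is the only stabilizer. If $H/S$ is not cyclic then, $p$ being odd, it contains
a subgroup $E\simeq(\ZZ/p)^2$. This acts freely on $Y$, so $H^i_{E,c}(Y;\FF_p)=0$ for $i>d$.
If $M=H_c^*(Y;\FF_p)$ lies in a single degree, then $H^i(E;M)=0$ for large $i$. Hence $M$ is a
free $\FF_p[E]$-module \cite[Theorem VI.8.5]{Brown}, which its dimension does not allow.
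Otherwise $M$ is one dimensional in two degrees, so $E$ acts trivially on it. Taking $a$ to be the
smaller degree, Lemma \ref{lem:count} gives $d+3\leq d+1$, a contradiction.
\end{proof}

\subsection{Asymptotic Betti numbers}
Fix a prime $p$, an integer $d$, and a nonprincipal ultrafilter $\omega$ on the natural numbers.
All limits in $n$ are taken along $\omega$, and statements depending on $n$ are only required to
hold for a set of $n$ belonging to $\omega$. Thus any sequence of nonnegative integers is either
constant or tends to infinity.

We say that a sequence $Y=(Y_n)$ of $d$-spaces is \emph{admissible} if there is some $B$ such that
$\dim H_c^*(Y_n;\FF_p)\leq B$. Consider the universal coefficient sequence
$$0\to H_c^j(Y_n;\ZZ)\otimes\ZZ/p^l\to H_c^j(Y_n;\ZZ/p^l)\to H_c^{j+1}(Y_n;\ZZ)[p^l]\to0.$$
It shows that $H_c^*(Y_n;\ZZ/p^l)$ is generated by $B$ elements for every $l$. For any abelian
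group $M$, the dimensions of $p^{l-1}M/p^lM$ and of $M[p^l]/M[p^{l-1}]$ are nonincreasing in $l$.
So the increments of the function $l\mapsto\lim_n\len H_c^j(Y_n;\ZZ/p^l)$ form a nonincreasing
sequence of nonnegative integers. Consequently
$$\beta^j(Y)=\lim_{l\to\infty}\frac1l\lim_n\len H_c^j(Y_n;\ZZ/p^l)$$
exists and is a nonnegative \emph{integer}. Put $\beta(Y)=\sum_j\beta^j(Y)$.

If $Y$ and $F$ are admissible and $F_n$ is closed in $Y_n$, then $Y\setminus F=(Y_n\setminus F_n)$
is admissible. If moreover $\beta(F)=0$, then $\beta(Y\setminus F)=\beta(Y)$. Both statements
follow from the long exact sequence. If the $X_n$ are oriented $d$-manifolds without boundary, all
with the same finitely generated homology, then Poincar\'e duality gives $\beta(X)=b(X_n)$.

\begin{lemma}\label{lem:smith}
Let $Y$ be admissible. Let $Z_n$ be cyclic $p$-groups with $|Z_n|\to\infty$, acting on $Y_n$ with
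at most $N$ stabilizers. There is a power $m>1$ of $p$ such that the sequence
$F_n=Y_n^{Z_n[m]}$ is admissible and $\beta(F)\leq\beta(Y)$.
\end{lemma}

\begin{proof}
Admissibility follows from \eqref{eq:smith}. Arrange the orders of the stabilizers in $N$ sequences,
allowing repetitions. Let $m>1$ be a power of $p$ exceeding the values of those which are constant.
Fix $l$ with $p^l\geq m$, and put $R=\ZZ/p^l$ and $E=Z_n[p^l]$. Every stabilizer has order either
less than $m$ or at least $p^l$. Hence $E$ fixes $F_n$ pointwise, and its stabilizers on
$Y_n\setminus F_n$ have order dividing $m$. Consider the exact sequence
$$H^{d}_{E,c}(Y_n;R)\to H^{d}_{E,c}(F_n;R)\to H^{d+1}_{E,c}(Y_n\setminus F_n;R).$$
By \eqref{eq:ss}, the first term has length at most $\len H_c^*(Y_n;R)$. The second term is
isomorphic to $H_c^*(F_n;R)$. The third is generated by $2B$ elements, by \eqref{eq:ss}, and it is
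killed by $m^{d+1}$, by \eqref{eq:kill}. So its length is bounded independently of $l$ and $n$.
Now take the limit in $n$, divide by $l$, and let $l\to\infty$.
\end{proof}

\begin{lemma}\label{lem:bad}
Let $Y$ be admissible with $\beta(Y)\in\{1,2\}$. Let $A_n$ be finite abelian $p$-groups acting on
$Y_n$ with at most $N$ stabilizers. Then there do not exist surjections $A_n\to(\ZZ/q_n)^2$, with
$q_n\to\infty$, whose kernels contain all the stabilizers.
\end{lemma}

\begin{proof}
Take a counterexample with $N$ minimal. Since $Y_n$ is nonempty, the quotient of $A_n$ by the kernel
of the action surjects onto $(\ZZ/q_n)^2$. Being abelian, it also contains a subgroup
$T_n\simeq(\ZZ/q_n)^2$. This subgroup acts effectively on $Y_n$ with at most $N$ stabilizers.

Suppose that the largest order of a stabilizer in $T_n$ tends to infinity. Then there are cyclic
subgroups $Z_n\leq T_n$ with $|Z_n|\to\infty$, each fixing some point. Let $F$ be the sequence given
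by Lemma \ref{lem:smith}. We have $\emptyset\neq F_n\neq Y_n$, and whether a point belongs to $F_n$
depends only on its stabilizer in $A_n$. So $A_n$ acts on each of $F_n$ and $Y_n\setminus F_n$ with
fewer than $N$ stabilizers. If $\beta(F)\neq0$ then $F$ is a counterexample, and if $\beta(F)=0$ then
$Y\setminus F$ is one. This contradicts the minimality of $N$.

Hence the orders of all stabilizers in $T_n$ divide a fixed integer $m$. Fix $l$, and put
$R=\ZZ/p^l$ and $E=T_n[p^l]=(q_n/p^l)T_n$. The order of the automorphism group of $H_c^*(Y_n;R)$
is bounded independently of $n$, and $q_n\to\infty$. So $E$ acts trivially on $H_c^*(Y_n;R)$.
For $i>d$, the group $H^i_{E,c}(Y_n;R)$ is generated by $(i+1)B$ elements and is killed by $m^{d+1}$.
Its length is thus bounded independently of $l$ and $n$.

Let $a$ be the least integer with $\beta^a(Y)\neq0$. Apply Lemma \ref{lem:count}, take the limit in
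$n$, divide by $l$ and let $l\to\infty$. We get
$$(d+3)\beta^a(Y)\leq(d+1)\bigl(\beta(Y)-\beta^a(Y)\bigr).$$
Therefore $\beta(Y)>2\beta^a(Y)\geq2$, a contradiction.
\end{proof}

\section{Actions on rational homology spheres and on manifolds with $b\leq3$}\label{s:main}

In this section we prove Theorem \ref{thm:main}. In case (2) we replace $X$ by $X'$. So in both
cases $X$ is a connected oriented $d$-manifold without boundary. Here a constant is a number
depending only on $d$ and $H_*(X;\ZZ)$.

A finite nilpotent group is the product of its Sylow subgroups. Hence, by Theorem \ref{thm:quoted},
it suffices to prove two statements on finite $p$-groups $G$ acting effectively on $X$
(smoothly, in case (2)):
\begin{enumerate}
\item[(a)] if $p$ exceeds some constant then $G$ is abelian;
\item[(b)] for each $p$, the group $G$ has an abelian subgroup whose index is bounded in terms of
$p$, $d$ and $H_*(X;\ZZ)$.
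\end{enumerate}
If $\chi(X)\neq0$, then $G$ has a subgroup of index at most $|\chi(X)|$ which fixes a point
\cite[proof of Lemma 2.1]{M24}. In case (2) this subgroup embeds in $\GL(d,\RR)$, so (a) and (b)
follow from Jordan's theorem. This settles the cases $b(X)=1$ and $b(X)=3$. From now on $b(X)=2$.

\begin{lemma}\label{lem:normal}
There are constants $C_1,m_1$ such that $G$ has a subgroup $G'$ of index at most $C_1$ which acts with
at most $C_0$ stabilizers, all of them normal in $G'$. In case (2) we may also require that
$g^{m_1}\in Z(G')$ for every $g\in G'$ which has a fixed point.
\end{lemma}

\begin{proof}
Take the subgroup with at most $C_0$ stabilizers given by Theorem \ref{thm:quoted}. It permutes these
stabilizers by conjugation. Let $G_2$ be the kernel of this permutation action. Then $G_2$, and every
subgroup of it, has at most $C_0$ stabilizers, all of them normal. In case (1) we take $G'=G_2$.

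In case (2), let $S$ be the stabilizer in $G_2$ of a point $x$. It embeds in $\GL(T_xX)$, so it has a
normal abelian subgroup of index at most some $J=J(d)$. Put $m_1=J!$. The subgroup $S_0$ generated by
the $m_1$-th powers of the elements of $S$ is abelian, and it is normal in $G_2$.

By Smith's inequality in ordinary cohomology \cite[Lemma 2.3]{M19}, the number of components of $X^S$
is at most a constant $B$. Let $g\in G_2$ preserve the component containing $x$. Then the
representations of $S_0$ on $T_xX$ and $T_{gx}X$ are isomorphic. So conjugation by $g$ permutes the
characters of $S_0$ which occur in $T_xX\otimes\CC$. There are at most $d$ of them, and they separate
the elements of $S_0$. Hence the centralizer of $S_0$ has index at most $B\,d!$ in $G_2$. We let $G'$
be the intersection of these centralizers over all stabilizers $S$ of $G_2$.
\end{proof}

We need two observations for case (1). Let $F$ be a nonempty proper closed subset of $X$, and let
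$R=\ZZ/p^l$. The complement of $F$ is a nonempty oriented manifold, and $H^0(X;R)\to H^0(F;R)$ is
injective. Therefore
\begin{equation}\label{eq:complement}
l\leq\len H_c^*(X\setminus F;R)\leq\len H^*(X;R)+\len H^*(F;R)-2l.
\end{equation}
Next, let $H\leq G'$ be generated by a Heisenberg pair, let $Z=[H,H]$, and let $m>1$ be a power of $p$.
If $y\notin X^{Z[m]}$, then $|H_y\cap Z|$ divides $m/p$. Since $H_y$ is normal in $H$, we have
$[H_y,H]\leq H_y\cap Z$. Commutators in $H$ are bimultiplicative, so
\begin{equation}\label{eq:central}
g^{m/p}\in Z(H)\quad\text{for all $g\in H_y$ and $y\notin X^{Z[m]}$.}
\end{equation}

\subsection{Proof of (a)}
Let $p>C_1$ be an odd prime dividing neither $m_1$ nor the order of the torsion of $H_*(X;\ZZ)$.
Then $G'=G$ and $\dim H_c^*(X;\FF_p)=2$. Suppose that $G$ is not abelian. By Lemma \ref{lem:pairs} it
contains a nonabelian subgroup $H$ generated by a Heisenberg pair.

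In case (2) put $Y=X$. In case (1) put $Y=X\setminus X^{Z[p]}$, where $Z=[H,H]$. In both cases $Y$ is
$H$-invariant, and $\dim H_c^*(Y;\FF_p)\in\{1,2\}$ by \eqref{eq:smith} and \eqref{eq:complement}.
The stabilizers of $H$ on $Y$ are central, by Lemma \ref{lem:normal} in case (2) and by
\eqref{eq:central} in case (1). Lemma \ref{lem:good} implies that $H/Z(H)$ is cyclic, which is absurd.

\subsection{Proof of (b)}
Fix $p$. By Lemma \ref{lem:pairs}, it suffices to bound the orders of the commutators of Heisenberg
pairs in the groups $G'$. Suppose that there is no bound. Then there are manifolds $X_n$, with the
dimension and the homology of $X$, and Heisenberg pairs $x_n,y_n$ in groups $G'_n$ acting on $X_n$ as in
Lemma \ref{lem:normal}, such that $[x_n,y_n]$ has order $p^{k_n}$ with $k_n\to\infty$. Put
$H_n=\la x_n,y_n\ra$ and $Z_n=[H_n,H_n]$.

We claim that there are an integer $t\geq0$ and an admissible sequence of $H_n$-invariant subsets
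$Y_n\subseteq X_n$ with $\beta(Y)\in\{1,2\}$, such that $g^{p^t}\in Z(H_n)$ whenever $g\in H_n$ fixes a
point of $Y_n$. In case (2) take $Y_n=X_n$, and let $p^t$ be the $p$-part of $m_1$. In case (1) apply
Lemma \ref{lem:smith} to the action of $Z_n$ on $X_n$. It gives $m=p^{t+1}$ such that
$F_n=X_n^{Z_n[m]}$ satisfies $\beta(F)\leq2$. Put $Y_n=X_n\setminus F_n$, which is nonempty because the
action is effective. If $F_n$ is empty then $\beta(Y)=2$. Otherwise \eqref{eq:complement} gives
$1\leq\beta(Y)\leq2$. The remaining property is \eqref{eq:central}, so the claim holds.

Let $j_n=\lceil k_n/2\rceil$. The subgroup $A_n$ generated by the $p^{j_n}$-th powers of $x_n$ and $y_n$
is abelian, and its image in $H_n/Z(H_n)$ is isomorphic to $(\ZZ/p^{k_n-j_n})^2$. Composing with
multiplication by $p^t$ we obtain a surjection $A_n\to(\ZZ/p^{k_n-j_n-t})^2$ which kills all stabilizers
of points of $Y_n$. This contradicts Lemma \ref{lem:bad}, and Theorem \ref{thm:main} is proved.

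\section{Bounding the nilpotency class}\label{s:class}

\begin{lemma}\label{lem:unipotent}
Given $d,r\geq1$ there are $M,N\geq1$ with the following property. Let a finite group $G$ act freely on
a connected $d$-manifold $P$, and trivially on $H^*(P;\ZZ)$. Let $V\simeq(\ZZ/p^k)^s$ be a normal
subgroup of $G$, with $s\leq r$. Then $(g^M-1)^N=0$ in $\End(V)$ for every $g\in G$.
\end{lemma}

\begin{proof}
The element $g$ acts on the spectral sequence
$$H^i(V;H^j(P;\ZZ))\Longrightarrow H^{i+j}(P/V;\ZZ),$$
whose limit vanishes above degree $d$. So for $i>d$ the group $H^i(V;\ZZ)$ has a $g$-invariant
filtration whose $d$ quotients are subquotients of the groups $H^{i-j-1}(V;H^j)$, $1\leq j\leq d$,
where $H^j=H^j(P;\ZZ)$. Each of these groups is an extension of $\Tor(H^{i-j}(V;\ZZ),H^j)$ by
$H^{i-j-1}(V;\ZZ)\otimes H^j$, and $g$ acts trivially on $H^j$. Consequently, if $i>d$ and a
polynomial $f(g)$ kills $H^{<i}(V;\ZZ)$, then $f(g)^{2d}$ kills $H^i(V;\ZZ)$.

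The group $H^{\leq d}(V;\ZZ)$ is generated by $D$ elements, for some $D=D(d,r)$. By the
Cayley--Hamilton theorem it is killed by $f(g)$, for some monic $f\in\ZZ[T]$ of degree $D$. Hence
$f(g)^{N_0}$ kills $H^{\leq2D+2}(V;\ZZ)$, where $N_0=(2d)^{2D+2}$. Let
$V^\vee=\Hom(V,\QQ/\ZZ)=H^2(V;\ZZ)$. By the K\"unneth formula, the cup product embeds $\Sym^jV^\vee$ in
$H^{2j}(V;\ZZ)$. So $f(g)^{N_0}$ kills $\Sym^jV^\vee$ for $1\leq j\leq D+1$.

Lift the action of $g$ on $V^\vee$ to an invertible $s\times s$ matrix $\tilde g$ over the $p$-adic
integers. Let $\lambda\in\overline{\QQ}_p$ be an eigenvalue of $\tilde g$, and let $v$ be the valuation
with $v(p)=1$. For $1\leq j\leq D+1$, the number $f(\lambda^j)^{N_0}$ is an eigenvalue of a matrix
divisible by $p^k$. So $f$ has a root $\mu_j$ with $v(\lambda^j-\mu_j)\geq\epsilon:=k/(N_0D)$. Two of the
$\mu_j$ coincide, and $\lambda$ is a unit. Therefore $v(\lambda^M-1)\geq\epsilon$ for $M=D!$.

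It follows that the nonleading coefficients of the characteristic polynomial of $\tilde g^M-1$ have
valuation at least $\epsilon$. By Cayley--Hamilton, so do the entries of $(\tilde g^M-1)^s$. Thus
$(g^M-1)^N$ kills $V^\vee$ for $N=rN_0D$. Since this holds for every $g$, the lemma follows by duality.
\end{proof}

\begin{lemma}\label{lem:kolchin}
Given $r,s,N$ there is some $e$ with the following property. Let $R$ be a commutative ring, and let
$G\leq\GL(s,R)$ be generated by $r$ elements. If $(g-1)^N=0$ for all $g\in G$, then any product of $e$
matrices of the form $g-1$, with $g\in G$, vanishes.
\end{lemma}

\begin{proof}
Consider the ring generated over $\ZZ$ by the entries of $r$ generic invertible matrices
$g_1,\dots,g_r$ and of their inverses. Let $R_0$ be its quotient by the entries of all matrices
$(w-1)^N$, with $w\in\la g_1,\dots,g_r\ra$. It suffices to treat the group generated by the $g_i$ over
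$R_0$. By Kolchin's theorem, a group of unipotent matrices over a field is conjugate to a group of upper
triangular matrices. So the entries of any product of $s$ factors $g_i-1$ lie in every prime ideal of
$R_0$, hence in its nilradical $\mathfrak n$. Since $R_0$ is Noetherian, $\mathfrak n^u=0$ for some $u$.
Thus all products of $e=su$ factors $g_i-1$ vanish. These products generate the $e$-th power of the
augmentation ideal as a left ideal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $P$ be the oriented frame bundle of $X'$. Its structure group is connected, so $H_*(P;\ZZ)$ is
finitely generated by the Serre spectral sequence. Every finite subgroup of $\Diff(X)$ acts freely on
$P$. By Minkowski's theorem, it has a subgroup of bounded index which acts trivially on $H^*(P;\ZZ)$.
Let $r$ be given by Theorem \ref{thm:quoted} for $X'$, and let $M,N$ be given by Lemma
\ref{lem:unipotent} for $\dim P$ and $r$.

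By Theorem \ref{thm:quoted} it suffices to prove the following. Any finite $p$-group $G\leq\Diff(X)$
acting trivially on $H^*(P;\ZZ)$ has a subgroup $G_1$ of bounded index and bounded class, and $G_1=G$
if $p\nmid M$.

Let $A$ be a maximal abelian normal subgroup of $G$. Let $p^{a_1}<\dots<p^{a_t}$ be the distinct orders
of its cyclic factors, so that $t\leq r$, and put $a_0=0$. Multiplication by $p^{a_{i-1}}$ identifies
the $G$-module $A[p^{a_i}]/A[p^{a_{i-1}}]$ with $V_i=p^{a_{i-1}}\cdot A[p^{a_i}]$. This is a normal
subgroup of $G$ of the form considered in Lemma \ref{lem:unipotent}. So $(g^M-1)^N=0$ on each $V_i$, for
all $g\in G$.

If $p\nmid M$ put $G_1=G$. Each $g$ is then a power of $g^M$, so $(g-1)^N=0$ on $V_i$. If $p\mid M$, let
$G_1$ consist of the elements which act on each $V_i$ as $1+pM\psi$ for some $\psi\in\End(V_i)$. This is a
subgroup of index at most $M^{2r^3}$ which contains $A$. For $g\in G_1$ we have $g^M-1=M(g-1)u$ on $V_i$,
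where $u\in1+p\ZZ[\psi]$ is a unit. Hence $M^N(g-1)^N=0$, and so $(g-1)^{2N}=0$.

In both cases Lemma \ref{lem:kolchin} gives some $e$, depending only on $r$ and $N$, such that $I^e$ kills
each $V_i$, where $I$ is the augmentation ideal of $\ZZ[G_1]$. Then $I^{re}$ kills $A$, so $A$ lies in
the $re$-th term of the upper central series of $G_1$. Moreover $\gamma_{re}(G_1)\subseteq1+I^{re}$
centralizes $A$, so it is contained in $A$. Therefore $G_1$ has class at most $2re$.
\end{proof}

\section{Actions on products of spheres}\label{s:products}

\subsection{Maps to spaces with finite homotopy groups}
Let $\Gamma$ be a finitely generated nilpotent group. It is \emph{good} in the sense of Serre
\cite[Chap. I, \S2.6]{Se}. In particular, for every finite abelian group $M$ the natural map
\begin{equation}\label{eq:good}
\varinjlim H^*(\Gamma/K;M)\to H^*(\Gamma;M)
\end{equation}
is an isomorphism, where $K$ runs over the finite index normal subgroups. The following consequence
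is standard in profinite homotopy theory.

\begin{lemma}\label{lem:factor}
Let $P$ be a simply connected CW complex with finitely many nonzero homotopy groups, all of them finite.
Any map $f:B\Gamma\to P$ factors up to homotopy through $B(\Gamma/K)$, for some finite index normal
subgroup $K$.
\end{lemma}

\begin{proof}
We use induction on the Postnikov tower. Let $P\to P'$ be a principal fibration with fiber $K(M,n)$,
and assume that the lemma holds for $P'$. After a homotopy, $f$ lifts a composition
$B\Gamma\to B(\Gamma/K)\to P'$. The obstruction to lifting the second arrow to $P$ lies in
$H^{n+1}(\Gamma/K;M)$ and vanishes on $\Gamma$. By \eqref{eq:good} it vanishes after shrinking $K$, so
there is a lift $u:B(\Gamma/K)\to P$. The map $f$ and the pullback of $u$ are two lifts of the same map,
so they differ by the action of a class in $H^n(\Gamma;M)$. After shrinking $K$ again this class comes from
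$\Gamma/K$, and we use it to modify $u$.
\end{proof}

\subsection{Fibrations with lens space fiber}
Let $m\geq3$ be odd and let $q\geq2$. Let $L=S^m/\mu_q$, where the group $\mu_q$ of $q$-th roots of unity
acts by scalar multiplication. Let $\mathcal B$ be the universal cover of the classifying space for
fibrations with fiber $L$ \cite{St}. For a map $w:Y\to\mathcal B$ we denote by $E(w)\to Y$ the induced
fibration.

We have $\pi_{i+1}(\mathcal B)=\pi_i(\Map(L,L),\mathrm{id})$ for $i\geq1$. Since $L$ is a simple space,
obstruction theory shows that this group is finite whenever all the groups $H^t(L;\pi_{t+i}L)$ are finite.
The only infinite homotopy group of $L$ is $\pi_mL=\ZZ$, and $H^t(L;\ZZ)$ is finite for $0<t<m$.
Hence $\pi_j(\mathcal B)$ is finite for $j\leq m$. Let $\mathcal B\to P$ be the Postnikov section which
kills the homotopy groups above degree $m$. Then $P$ satisfies the hypothesis of Lemma \ref{lem:factor}, and
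\begin{equation}\label{eq:postnikov}
[Y,\mathcal B]\to[Y,P]\quad\text{is bijective for CW complexes $Y$ with $\dim Y\leq m$.}
\end{equation}

Let $\kappa\in H^2(\mathcal B;\ZZ/q)=H^2(P;\ZZ/q)$ be the transgression of the canonical generator of
$H^1(L;\ZZ/q)$. Suppose that $Y$ is connected and $\pi_2(Y)=0$. Then $\pi_1E(w)$ is a central extension of
$\pi_1Y$ by $\pi_1L=\ZZ/q$. With the appropriate sign convention, the class of this extension is
$$w^*\kappa\in H^2(Y;\ZZ/q)=H^2(\pi_1Y;\ZZ/q).$$
This follows from the naturality of transgression, applied to the map from $E(w)\to Y$ to
$B\pi_1E(w)\to B\pi_1Y$.

\subsection{Proof of Theorem \ref{thm:products}}
Put $\Pi=S^{d_1}\times\dots\times S^{d_h}$ and $D=\dim\Pi$. We first construct the actions up to homotopy.

\begin{lemma}\label{lem:complex}
Every finite index subgroup $\Lambda\leq\Gamma$ contains a finite index normal subgroup $K$ of $\Gamma$ for
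which there is a finite connected CW complex $E$ with $\dim E\leq D$, $\pi_1E\simeq\Gamma/K$, and universal
cover homotopy equivalent to $\Pi$.
\end{lemma}

\begin{proof}
We use induction on $h$, starting with the trivial case $h=0$. Choose a central subgroup $Z\simeq\ZZ$ of
$\Gamma$ such that $\Gamma'=\Gamma/Z$ is torsion free. Choose $q\geq2$ with $qZ\leq\Lambda$. Put
$\Delta=\Gamma/qZ$ and $\bar\Lambda=\Lambda/qZ$, and let $\pi:\Delta\to\Gamma'$ be the projection. Define
$L,\mathcal B,P$ as above, with $m=d_h$.

We may realize $B\Gamma\to B\Gamma'$ as a principal bundle under the circle $T=S^1/\mu_q$. This circle acts
on $L$, and an orbit map induces the reduction $\ZZ\to\ZZ/q$ on fundamental groups. Hence the associated
bundle $B\Gamma\times_TL\to B\Gamma'$ has total space with fundamental group $\Delta$. Since $BT$ is simply
connected, this bundle is classified by a map $B\Gamma'\to\mathcal B$. By Lemma \ref{lem:factor}, its
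composition with $\mathcal B\to P$ factors up to homotopy as
$$B\Gamma'\to BG_0\overset{u}{\longrightarrow}P$$
for a finite quotient $G_0$ of $\Gamma'$. Let $\widetilde G_0$ be the central extension of $G_0$ by $\ZZ/q$
with class $u^*\kappa$. Then $\Delta\simeq\Gamma'\times_{G_0}\widetilde G_0$. The kernel $N$ of
$\Delta\to\widetilde G_0$ has finite index, and $\pi$ maps it isomorphically onto the kernel of
$\Gamma'\to G_0$.

Apply the inductive hypothesis to $\pi(N\cap\bar\Lambda)\leq\Gamma'$. We obtain a finite quotient
$G'=\Gamma'/K'$, with $K'\leq\pi(N\cap\bar\Lambda)$, and a finite complex $E'$ with $\pi_1E'\simeq G'$ and
$\dim E'\leq d_1+\dots+d_{h-1}\leq m$. Its universal cover $\widetilde E'$ is homotopy equivalent to
$\Pi'=S^{d_1}\times\dots\times S^{d_{h-1}}$. The subgroup $N'=N\cap\pi^{-1}(K')$ is normal in $\Delta$, it is
contained in $\bar\Lambda$, and
$$\Delta/N'\simeq G'\times_{G_0}\widetilde G_0.$$
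Let $K\leq\Lambda$ be the preimage of $N'$ in $\Gamma$.

By \eqref{eq:postnikov}, the composition $E'\to BG'\to BG_0\to P$ lifts up to homotopy to a map
$w:E'\to\mathcal B$. Since $\pi_2(E')=0$, the group $\pi_1E(w)$ is the extension of $G'$ classified by the
pullback of $u^*\kappa$. So $\pi_1E(w)\simeq\Delta/N'=\Gamma/K$. Working over one cell of $E'$ at a time, we see
that $E(w)$ is homotopy equivalent to a finite complex $E$ of dimension at most $\dim E'+m\leq D$.

Finally, the map $\widetilde E'\to BG'$ is null homotopic. By \eqref{eq:postnikov}, so is the pullback of $w$
to $\widetilde E'$. Hence the fibration is fiber homotopically trivial over $\widetilde E'$, and $E(w)$ has a
covering homotopy equivalent to $\Pi'\times L$. Its universal cover is thus homotopy equivalent to
$\Pi'\times S^m=\Pi$.
\end{proof}

Let $k=d_{h+1}\geq D$. We may assume that $E$ is a finite simplicial complex of dimension at most $D$, and we
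embed it in $\RR^{D+k+1}$. Let $W$ be a smooth regular neighborhood of $E$. The codimension of $E$ is at least
$3$, so $\pi_1\partial W\simeq\pi_1W\simeq\Gamma/K$. The universal cover $\widetilde W$ is a compact
parallelizable manifold with simply connected boundary, and it is homotopy equivalent to $\Pi$. The group
$\Gamma/K$ acts freely and smoothly on $\partial\widetilde W$.

Since $\dim\widetilde W\geq2D+1$, a homotopy equivalence $\Pi\to\widetilde W$ can be deformed to an embedding in
the interior. Its normal bundle is stably trivial and has rank $k+1>D$, so it is trivial. The complement of an
open tubular neighborhood is simply connected by general position. By excision and duality, it is an
$h$-cobordism between $\Pi\times S^k$ and $\partial\widetilde W$. Its dimension is at least $7$, so the
$h$-cobordism theorem gives a diffeomorphism $\partial\widetilde W\cong\Pi\times S^k$. This proves Theorem
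\ref{thm:products}.

\subsection{Proof of Theorem \ref{thm:char}}
Clearly (2) implies (1). Theorems \ref{thm:class} and \ref{thm:quoted} show that (1) implies (3), because (3)
passes to quotients.

Assume (3). Each $G\in\mathcal G$ is a quotient of the free group $F$ of rank $r+C$. Let $R$ be the intersection
of all subgroups of $F$ of index at most $C$. It is a normal subgroup of some finite index $k$. Any surjection
$F\to G$ sends $R$ into a nilpotent subgroup of class at most $c$, so it factors through
$\Phi=F/\gamma_{c+1}(R)$. The normal subgroup $\Gamma=R/\gamma_{c+1}(R)$ of $\Phi$ is a finitely generated free
nilpotent group, hence torsion free. Let $X$ be a product of spheres given by Theorem \ref{thm:products} for
$\Gamma$.

Given a surjection $\Phi\to G$, choose a finite index normal subgroup $K$ of $\Gamma$, contained in its kernel,
such that $\Gamma/K$ acts freely and smoothly on $X$. Then $\Phi$ acts smoothly, by right translations, on
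$$\{f:\Phi\to X\mid f(\gamma\phi)=\gamma f(\phi)\text{ for all }\gamma\in\Gamma,\ \phi\in\Phi\}\cong X^k.$$
The kernel of this action is the intersection of the $\Phi$-conjugates of $K$. So the image of $\Phi$ in
$\Diff(X^k)$ is a finite group which surjects onto $G$. This proves (2).

\end{document}
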